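\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\bD{\mathbb{D}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\fh{\mathfrak{h}}
\def\eps{\varepsilon}
\def\oG{\overline{\mathcal{G}}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{A functional limit theorem for the KPZ equation\\ under Ornstein--Uhlenbeck dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

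\begin{abstract}
\noindent We let the white noise of the Kardar--Parisi--Zhang (KPZ) equation evolve by the Ornstein--Uhlenbeck dynamics of Malliavin calculus. We prove that, on the dynamical time scale $T^{-1/3}$, the rescaled narrow wedge solutions converge as $T\to\infty$ to a stationary reversible Markov process on the directed landscape. No subsequence is needed, and the limit is described by the landscape alone: its Dirichlet form is the closure of an explicit form given by the overlap of geodesics. As a consequence, the Wiener chaos expansions of the height and of its spatial average have scaling limits. The main step is a stability estimate for the Malliavin derivative of the solution. It allows us to compare semigroups one thin time slab at a time.
\end{abstract}

\noindent {\em MSC 2020:} Primary 60H15, 60F17; Secondary 60H07, 60J46, 60K35

\vspace{1mm}

\noindent {\em Keywords:} Kardar--Parisi--Zhang equation, directed landscape, Malliavin calculus, Ornstein--Uhlenbeck semigroup, Dirichlet form, Wiener chaos

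\section{Introduction}

Malliavin calculus is the usual route to limit theorems for stochastic partial differential equations at a fixed time. For the KPZ equation at large times, the limit is the directed landscape, and the underlying Gaussian noise is lost. We show here that the calculus nevertheless survives: the Ornstein--Uhlenbeck semigroup, its Dirichlet form and the Wiener chaos expansion all have scaling limits.

Let $\xi$ be a white noise on $\bR^2$, and let $\cG(t,x;s,y)$, $t>s$, be the Green function of the stochastic heat equation (SHE):
\[
\partial_t\cG=\tfrac12\partial_x^2\cG+\cG\,\xi,\qquad \cG(s,\cdot\,;s,y)=\delta_y .
\]
The KPZ solution with narrow wedge initial data is $h(t,x)=\log\cG(t,x;0,0)$. In the line of work started in \cite{HNV} and continued in \cite{CKNP}, one studies spatial averages such as
\[
S_N(t)=\int_0^N\big(h(t,x)-\bE[h(t,x)]\big)\,\ud x .
\]
Gu and Pu \cite{GP} proved that $S_N/\sqrt{N\log N}$ converges to $\sqrt2$ times a Brownian motion, in finite-dimensional distributions. Balan, Chen and Wang \cite{BCW} upgraded this to a functional limit theorem away from time zero. Both articles use the fact that the Malliavin derivative of $h$ is the density of a directed polymer. The limit in \cite{GP} comes entirely from the first Wiener chaos. Its authors point out that this picture cannot persist at large times, and they propose the overlap of polymer paths as the quantity to study there.

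\medskip

We now describe the large-time regime. Let $\bR^4_\uparrow=\{u=(a,y;b,x):a<b\}$ and $c_T=2^{1/3}T^{2/3}$, and define
\[
h^T(u)=\log\cG(Tb,c_Tx;Ta,c_Ty),\qquad
\fh^T(u)=2^{1/3}T^{-1/3}\Big(h^T(u)+\frac{T(b-a)}{24}\Big).
\]
By Theorem 1.5 of \cite{Wu}, $\fh^T$ converges in law in $C(\bR^4_\uparrow)$ to the {\em directed landscape} $\cL$ of \cite{DOV}. The topology is that of locally uniform convergence. The restrictions of $\cL$ to time intervals with disjoint interiors are independent, and
\begin{equation}\label{compose}
\cL(a,y;b,x)=\max_{z\in\bR}\big(\cL(a,y;s,z)+\cL(s,z;b,x)\big),\qquad a<s<b .
\end{equation}
For fixed $u$ and $s$, the maximizer is a.s.\ unique. It is the position $\pi_u(s)$ of the {\em geodesic} of $u$ \cite{DOV}. The landscape is a black noise \cite{HP}, so it does not come with a chaos expansion or a derivative operator.

Let $(\xi_\eps)_{\eps\in\bR}$ be the stationary Ornstein--Uhlenbeck (OU) process of white noises:
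\[
\bE[\xi_\eps(\varphi)\xi_{\eps'}(\varphi')]=e^{-|\eps-\eps'|}\langle\varphi,\varphi'\rangle_{L^2(\bR^2)} .
\]
We denote by $\fh^T_\lambda$ the field $\fh^T$ computed from the noise $\xi_{\lambda T^{-1/3}}$.

The study of polymers under these dynamics goes back to Chatterjee \cite{Cha}. For Brownian last passage percolation of size $n$, Ganguly and Hammond \cite{GH} identified $n^{-1/3}$ as the scale at which geodesics stop overlapping, up to a subpolynomial correction. Noise sensitivity of geometric last passage percolation is proved in \cite{AHT}, and temperature chaos for the continuum polymer in \cite{GGH}. Closest to the present article is the recent work of Bhatia \cite{Bha}, which exhibits a non-trivial dynamics on the directed landscape. We do not use \cite{Bha}, and we do not compare its dynamics with ours.

The question we address is what happens {\em at} the critical scale. Do the dynamics converge? Is the limit a Markov process, although $\fh^T$ carries much more information than $\cL$? What is its generator? For planar percolation, the scaling limit of the critical dynamics and its Markov property are due to Garban, Pete and Schramm \cite{GPS}. To our knowledge, these questions were open for the KPZ equation.

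\medskip

Let $H=L^2(\sigma(\cL))$. Let $\cC\subset H$ be the dense subspace of {\em cylinder functions}
\[
f=\Phi(\cL(u_1),\dots,\cL(u_k)),
\]
where $\Phi$ is smooth and bounded, with bounded derivatives of all orders. For such $f$, set
\begin{equation}\label{def-E}
\cE(f,f)=\frac{2^{2/3}}{6}\sum_{i,j=1}^k\bE\Big[\partial_i\Phi\,\partial_j\Phi\,\big|\{s:\pi_{u_i}(s)=\pi_{u_j}(s)\}\big|\Big].
\end{equation}
Here $|\cdot|$ is Lebesgue measure, and $s$ ranges over the times at which both geodesics are defined. Our main result is the following.

\begin{theorem}\label{T:main}
\begin{itemize}
\item[(i)] The form $\cE$ is well defined and closable in $H$. Let $A$ be the non-negative self-adjoint operator associated with its closure. There is a stationary reversible Markov process $(\cL_\lambda)_{\lambda\in\bR}$ with values in $C(\bR^4_\uparrow)$, whose marginal is the directed landscape and whose transition semigroup is $e^{-\lambda A}$.
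\item[(ii)] For any $\lambda_1,\dots,\lambda_m\in\bR$, as $T\to\infty$,
\[
(\fh^T_{\lambda_1},\dots,\fh^T_{\lambda_m})\stackrel{d}{\longrightarrow}(\cL_{\lambda_1},\dots,\cL_{\lambda_m})\quad\mbox{in }C(\bR^4_\uparrow)^m .
\]
\item[(iii)] For fixed $a<b$, the process $(\lambda,y,x)\mapsto\cL_\lambda(a,y;b,x)$ has a continuous modification, which is the limit in law of $\fh^T_\lambda(a,y;b,x)$ in $C(\bR^3)$.
\end{itemize}
\end{theorem}

Replacing $T$ by $q^3T$ in (ii) shows that the limit is scale invariant: for any $q>0$, it has the same law as $q^{-1}\cL_{\lambda/q}(q^3a,q^2y;q^3b,q^2x)$.

The theorem also describes the chaos expansion at large times. Let $J_n$ be the projection on the $n$-th Wiener chaos.

\begin{corollary}\label{C:chaos}
Let $F_T$ be either $2^{1/3}T^{-1/3}(h(T,0)-\bE[h(T,0)])$, or $S_N(T)/T$ with $N=\alpha c_T$ for a fixed $\alpha>0$. Let $F\in H$ be the corresponding functional of $\cL$. Then the measures
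\[
\sum_{n\ge1}\|J_nF_T\|_2^2\,\delta_{nT^{-1/3}}
\]
converge weakly to the spectral measure of $F$ for the operator $A$. Moreover, for any $u=(a,y;b,x)$,
\begin{equation}\label{nontrivial}
\bE|\cL_\lambda(u)-\cL_0(u)|^2\sim\frac{2^{2/3}}{3}(b-a)|\lambda|\quad\mbox{as }\lambda\to0 .
\end{equation}
\end{corollary}

In particular, the limiting dynamics are not constant, and a positive fraction of the variance of $h(T,0)$ sits in chaoses of order $T^{1/3}$. We do not prove that $(\cL_\lambda)$ is ergodic.

\medskip

There are two obstacles. A weak limit of semigroups need not be a semigroup. Also, a form known only on cylinder functions may have many closed extensions. We remove both obstacles by cutting physical time into thin slabs. The semigroup is a tensor product over the slabs, as in Tsirelson's theory of noises \cite{Tsi}. We show that on a slab $I$ it agrees with its first-order expansion in $\lambda$, up to errors whose sum over the slabs tends to zero. A Lindeberg replacement, slab by slab, then gives both the Markov property and uniqueness.

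The error estimate says that the Malliavin derivative at time $s$ is stable under a perturbation of the noise near $s$. This is a microscopic statement, and it must be proved without any loss over the $\log T$ intermediate scales. We compare the solution with two jointly stationary solutions. The comparison, and the use of independence on the two sides of a maximum, are modelled on arguments of Bal\'azs, Busani and Sepp\"al\"ainen for last passage percolation \cite{BBS1,BBS2}. Finally, a one-sided variational inequality shows that the overlap of two polymers converges to $1/6$ times the overlap of the geodesics.

\medskip

Section \ref{S:prelim} collects the tools, Section \ref{S:proof} contains the proofs, and Appendix \ref{S:app} has two auxiliary estimates.

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $p_t$ for the heat kernel, and $\osc_Q$ for the oscillation on an interval $Q$. The constants $C,c>0$ may change from line to line and never depend on $T$.

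\section{Preliminaries}\label{S:prelim}

\subsection{Malliavin calculus}

We refer to \cite{Nua} for the basic theory. Let $\cH=L^2(\bR^2)$, and let $D$ be the Malliavin derivative. For a Borel set $I\subset\bR$ of times, put $D_IF=1_{I\times\bR}DF$. Let $\cN_I$ be the number operator of the noise in $I\times\bR$, so that $\langle F,\cN_IF\rangle=\bE\|D_IF\|_\cH^2$. We write $\cN=\cN_\bR=\sum_nnJ_n$.

Let $\tilde\xi$ be an independent copy of $\xi$. To {\em perturb the noise on $I$} means to replace $\xi$ by $e^{-\eps}\xi+\sqrt{1-e^{-2\eps}}\,\tilde\xi$ on $I\times\bR$. We denote by $X^{\eps,I}$ the functional $X$ evaluated at the perturbed noise. Mehler's formula reads $\bE[X^{\eps,I}|\xi]=e^{-\eps\cN_I}X$. We use three standard facts.

\medskip

(i) {\em Monotonicity.} For $X$ with values in a Hilbert space, the quantity
\begin{equation}\label{mono}
\bE\|X-X^{\eps,I}\|^2=2\langle X,(1-e^{-\eps\cN_I})X\rangle
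\end{equation}
is non-decreasing in $\eps$ and in $I$.

(ii) {\em The Maurey--Pisier inequality} \cite{Pis}. For $p\ge2$ and $F\in\bD^{1,p}$,
\begin{equation}\label{MP}
\|F-F^{\eps,I}\|_p\le C_p\sqrt\eps\,\big\|\|D_IF\|_\cH\big\|_p .
\end{equation}
Indeed, rotate $(\xi,\tilde\xi)$ on $I\times\bR$ through the angle $\arccos e^{-\eps}\le\sqrt{2\eps}$. At each angle, the derivative of the noise is an independent white noise.

(iii) {\em The second-order remainder.} Let $\psi(x)=x-1+e^{-x}\ge0$. For $F\in\bD^{1,2}$,
\begin{equation}\label{remainder}
\langle F,\psi(\eps\cN_I)F\rangle\le\frac\eps2\,\bE\|D_IF-(D_IF)^{\eps,I}\|_\cH^2+\eps^2\,\bE\|D_IF\|_\cH^2 .
\end{equation}
This follows from \eqref{mono} and the inequality $\psi(\eps n)\le\eps n(1-e^{-\eps(n-1)})+\eps^2n$, because $D_I$ lowers $\cN_I$ by one.

\subsection{Green function of SHE}

Set $\oG(t,x;s,y)=\cG(t,x;s,y)/p_{t-s}(x-y)$. We use the following known results.

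\medskip

(G1) \cite{AJRS} The field $\cG$ is continuous and positive, and satisfies the Chapman--Kolmogorov relation. The law of $\oG$ is invariant under translations, time reversal and shears. All positive and negative moments of $\oG$ are bounded when $t-s$ is bounded. For $y<y'$, the ratio $\cG(t,x;s,y')/\cG(t,x;s,y)$ is non-decreasing in $x$.

(G2) \cite{CG1,CG2,CGH} For $p\ge1$, $t\ge2$ and $|x|\le t^{2/3}$,
\[
\big\|\log\oG(t,0;0,0)+\tfrac t{24}\big\|_p\le C_pt^{1/3},\qquad
\big\|\log\oG(t,x;0,0)-\log\oG(t,0;0,0)\big\|_p\le C_p|x|^{1/2}.
\]
These bounds follow from the one-point tail bounds of \cite{CG1,CG2} and from Theorem 1.3 of \cite{CGH}.

(G3) \cite{DZ} Fix $\gamma\in(0,1)$. The density $z\mapsto D_{\gamma t,z}h(t,0)$, centered at its mode, converges in law, locally uniformly, as $t\to\infty$. The limit is a random probability density whose law does not depend on $\gamma$.

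\medskip

By (G2) and Lemma \ref{L:sheet}, for each time interval $[s,t]$ of length $\sigma\ge2$ there is a random variable $\Xi$, with moments bounded uniformly in $\sigma$, such that
\begin{equation}\label{sheet}
\Big|\log\oG(t,x;s,y)+\frac\sigma{24}\Big|\le\Xi\,\sigma^{1/3}\Big(1+\frac{|x|+|y|}{\sigma^{2/3}}\Big)\quad\mbox{for all }x,y\in\bR .
\end{equation}

Let $f,g$ be non-zero positive measures with $\iint p_{t-s}(x-y)f(\ud y)g(\ud x)<\infty$, and let
\[
F=\log\iint\cG(t,x;s,y)f(\ud y)g(\ud x).
\]
By Jensen's inequality and (G1), $e^F$ has all positive and negative moments. As in \cite{GP,BCW}, the chain rule gives, for $s<\tau<t$,
\[
D_{\tau,z}F=e^{-F}\iint\cG(t,x;\tau,z)\cG(\tau,z;s,y)f(\ud y)g(\ud x),
\]
which is a probability density in $z$.

\begin{lemma}\label{L:moments}
For $k=2,3$ and $p\ge2$, with constants independent of $f,g,s,t$,
\begin{align}
\Big\|\int_\bR(D_{\tau,z}F)^k\,\ud z\Big\|_p&\le C_p\big(1+(\tau-s)^{-1/2}+(t-\tau)^{-1/2}\big)^{k-1},\label{Lk}\\
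\|F-F^{\eps,I}\|_p&\le C_p\sqrt{\eps(1+|I|)}.\label{poinc}
\end{align}
\end{lemma}

\begin{proof}
Put $s'=s\vee(\tau-1)$ and $t'=t\wedge(\tau+1)$, and condition on the noise outside $[s',t']$. By the Chapman--Kolmogorov relation,
\[
D_{\tau,z}F=\frac{\iint q^{y,x}(z)\,\oG(t',x;\tau,z)\,\oG(\tau,z;s',y)\,m(\ud y,\ud x)}{\iint\oG(t',x;s',y)\,m(\ud y,\ud x)} .
\]
Here $m$ is a probability measure determined by the conditioning, and $q^{y,x}$ is the density at time $\tau$ of the Brownian bridge from $(s',y)$ to $(t',x)$. Apply Jensen's inequality to the inverse of the denominator, and then the inequalities of H\"older and Minkowski. By (G1), every conditional $L^p$ norm of $D_{\tau,z}F$ is at most $C_p\iint q^{y,x}(z)\,\ud m$. The last integral is a probability density in $z$, bounded by $C(1+(\tau-s)^{-1/2}+(t-\tau)^{-1/2})$. This gives \eqref{Lk}. Then \eqref{poinc} follows from \eqref{MP}.
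\end{proof}

For $u=(a,y;b,x)$, we write
\[
\cR_u(s,z)=D_{Ts,z}h^T(u),\qquad \langle\cR_u,\cR_v\rangle_I=\int_I\int_\bR\cR_u(s,z)\cR_v(s,z)\,\ud z\,\ud s ,
\]
and we denote by $\|\cdot\|_I$ the corresponding norm. Thus time is rescaled, space is not, and $\|D_{TI}h^T(u)\|_\cH^2=T\|\cR_u\|_I^2$. Note that $\cR_u$ is a function of $\fh^T$.

Let $x^*_u$ be the leftmost maximizer of $\cR_u(s,\cdot)$, for a fixed $s\in(a,b)$. Take a Skorokhod coupling in which $\fh^T\to\cL$ a.s.\ along a sequence. Then, for every $\delta>0$,
\begin{equation}\label{concentrate}
x_u^*/c_T\to\pi_u(s)\quad\mbox{and}\quad\int_{|z-x_u^*|>\delta c_T}\cR_u(s,z)\,\ud z\to0\quad\mbox{in probability}.
\end{equation}
This is Laplace's method. On compact sets we use the uniqueness of the maximizer in \eqref{compose}, and outside them we use \eqref{sheet}.

\subsection{Jointly stationary solutions}

Let $\theta>0$. Let $Y^1,Y^2$ be independent two-sided Brownian motions with drifts $-\theta$ and $\theta$. Set
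\begin{equation}\label{horizon}
V^-=Y^1,\qquad V^+(x)=Y^1(x)+\log\Big(1+\Gamma\int_0^xe^{Y^2-Y^1}\Big),\qquad\Gamma=\Big(\int_{-\infty}^0e^{Y^2-Y^1}\Big)^{-1}.
\end{equation}
This pair has stationary increments, and the following holds.

\medskip

(S1) \cite{GRSS} The process $V^\pm$ is a Brownian motion with drift $\pm\theta$. If $e^{V^-}$ and $e^{V^+}$ are evolved by the SHE with the same independent noise, then the joint law of the increments of their logarithms is preserved.

(S2) \cite{Duf,OY} The variable $\Gamma$ has the Gamma law with shape $2\theta$, and it is independent of $(V^+(x))_{x\le0}$.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

The theorem rests on two statements about the Malliavin derivative.

\begin{proposition}\label{P:stable}
Fix $u=(a,y;b,x)$, $s\in(a,b)$ and $\lambda>0$. Let $\cR'_u$ be obtained by perturbing the noise on $T[s-\ell,s+\ell]$, with $\eps=\lambda T^{-1/3}$. Then
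\[
\lim_{\ell\to0}\limsup_{T\to\infty}\bE\int_\bR|\cR_u(s,z)-\cR'_u(s,z)|^2\,\ud z=0 .
\]
\end{proposition}

\begin{proposition}\label{P:overlap}
Fix $u,v\in\bR^4_\uparrow$ and an interval $I$. In any Skorokhod coupling,
\[
\langle\cR_u,\cR_v\rangle_I\to\frac16\big|\{s\in I:\pi_u(s)=\pi_v(s)\}\big|\quad\mbox{in }L^1(\Omega).
\]
\end{proposition}

Below, $\Pi$ is a finite partition of a compact time interval $J$ into intervals, and $|\Pi|$ is its mesh. By \eqref{mono}, \eqref{Lk} and dominated convergence in $s$, Proposition \ref{P:stable} implies
\begin{equation}\label{stable-sum}
\lim_{|\Pi|\to0}\sum_{I\in\Pi}\limsup_{T\to\infty}\bE\|\cR_u-\cR_u^{\eps,TI}\|_I^2=0,\qquad\eps=\lambda T^{-1/3}.
\end{equation}

We first deduce the theorem from the two propositions. They are proved in Sections \ref{S:local}--\ref{S:overlap}.

\subsection{The limit semigroup}

For a bounded continuous function $f$ on $C(\bR^4_\uparrow)$, we write $f^T=f(\fh^T)$. Let $H_J\subset H$ and $\cC_J\subset\cC$ consist of the functions which involve only times in $J$. By independence and \eqref{compose},
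\[
H_J=\bigotimes_{I\in\Pi}H_I .
\]
Let $\cE_I$ be the form \eqref{def-E} with $s$ restricted to $I$. Throughout this subsection, $\eps=\lambda T^{-1/3}$.

\begin{lemma}\label{L:energy}
Let $f\in\cC_J$ and $\lambda>0$, and put $\beta_I=\limsup_{T\to\infty}\langle f^T,\psi(\eps\cN_{TI})f^T\rangle$. Then
\[
\lim_{T\to\infty}\langle f^T,\eps\cN_{TI}f^T\rangle=\lambda\,\cE_I(f,f)\qquad\mbox{and}\qquad\lim_{|\Pi|\to0}\sum_{I\in\Pi}\beta_I=0 .
\]
\end{lemma}

\begin{proof}
We have $D_{Ts,z}f^T=2^{1/3}T^{-1/3}\sum_i\partial_i\Phi\,\cR_{u_i}(s,z)$. So the first limit follows from Proposition \ref{P:overlap}. By \eqref{remainder},
\[
\beta_I\le C\sum_i\limsup_{T\to\infty}\Big(\bE\|\cR_{u_i}-\cR_{u_i}^{\eps,TI}\|_I^2+\bE\big[|\nabla\Phi-(\nabla\Phi)^{\eps,TI}|^2\,\|\cR_{u_i}\|_I^2\big]\Big).
\]
By Lemma \ref{L:moments} and the Cauchy--Schwarz inequality, the second expectation is at most $C|I|^2+o(1)$. We conclude by \eqref{stable-sum}.
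\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By \eqref{poinc}, for every $p\ge2$, locally uniformly in $u$,
\begin{equation}\label{holder}
\|\fh^T_\lambda(u)-\fh^T_{\lambda'}(u)\|_p\le C_p|\lambda-\lambda'|^{1/2}.
\end{equation}
The pairs $(\fh^T_0,\fh^T_\lambda)$ are tight. Any sequence $T\to\infty$ therefore has a subsequence along which they converge in law for all rational $\lambda$, and then for all $\lambda$ by \eqref{holder}. We work along this subsequence. The limits define self-adjoint contractions $P_\lambda$ of $H$ by
\[
\langle f,P_\lambda g\rangle=\lim\langle f^T,e^{-\eps\cN}g^T\rangle,\qquad f,g\mbox{ bounded and continuous}.
\]
By \eqref{holder}, $P_\lambda$ is strongly continuous in $\lambda\ge0$.

The OU processes on disjoint time intervals are independent. Hence $P_\lambda$ preserves each $H_I$, and on $H_J$ it is the tensor product of its restrictions $P^I_\lambda$ to $H_I$. We let $P^I_\lambda$ act on $H_J$ as the identity on the other factors. Then
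\begin{equation}\label{PI}
\langle f,P^I_\lambda g\rangle=\lim\langle f^T,e^{-\eps\cN_{TI}}g^T\rangle
\end{equation}
for bounded continuous $f,g\in H_J$. This is clear for products over the intervals of $\Pi$. It extends by density, because $\|f^T\|_2\to\|f\|_2$ for every bounded continuous $f$.

We will twice use the following telescoping identity. If $X_I,Y_I$ are contractions of $H_I$, then
\begin{equation}\label{telescope}
\bigotimes_{I\in\Pi}X_I-\bigotimes_{I\in\Pi}Y_I=\sum_{I\in\Pi}(X_I-Y_I)\otimes K_I,
\end{equation}
where $K_I$ is a contraction acting on the factors other than $H_I$.

\medskip

{\em Step 1: the Markov property.} Put $\Delta_I=P^I_{2\lambda}-(P^I_\lambda)^2$. Passing to the limit in the Cauchy--Schwarz inequality gives $|\langle f,P^I_\lambda g\rangle|\le\|f\|_2\langle g,P^I_{2\lambda}g\rangle^{1/2}$. Thus $\Delta_I\ge0$. Since $(1-P^I_\lambda)^2\ge0$, we also have
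\[
\Delta_I\le1-2P^I_\lambda+P^I_{2\lambda}.
\]
As $(1-e^{-x})^2\le2\psi(x)$, relation \eqref{PI} gives $\langle f,\Delta_If\rangle\le2\beta_I$ for $f\in\cC_J$. The operator $\Delta_I^{1/2}$ commutes with $K_I$, so \eqref{telescope} yields
\[
|\langle f,(P_{2\lambda}-P_\lambda^2)f\rangle|\le\sum_{I\in\Pi}\langle f,\Delta_If\rangle\le2\sum_{I\in\Pi}\beta_I .
\]
By Lemma \ref{L:energy}, $P_{2\lambda}=P_\lambda^2$. Expanding the square, we obtain
\begin{equation}\label{strong}
\|e^{-\eps\cN}g^T-f^T\|_2\to\|P_\lambda g-f\|_2\qquad\mbox{for all bounded continuous }f,g .
\end{equation}

Let $\lambda_1<\dots<\lambda_m$, and write $\bE\prod_ig_i(\fh^T_{\lambda_i})$ using the Markov property of the OU process. By \eqref{strong}, the innermost semigroup applied to $g_m^T$ can be replaced by $f^T$, where $f$ is a bounded continuous approximation of $P_{\lambda_m-\lambda_{m-1}}g_m$. By induction,
\begin{equation}\label{fdd}
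\bE\prod_{i=1}^mg_i(\fh^T_{\lambda_i})\to\big\langle g_1,P_{\lambda_2-\lambda_1}\big(g_2\cdots P_{\lambda_m-\lambda_{m-1}}g_m\big)\big\rangle .
\end{equation}
Taking $m=3$ and $g_2=1$ shows that $(P_\lambda)$ is a semigroup. Hence $\fh^T_\lambda$ converges, in finite-dimensional distributions, to a stationary reversible Markov process.

\medskip

{\em Step 2: the form on cylinder functions.} Write $P^I_\lambda=e^{-\lambda A_I}$. Let $\cE^P$ and $\cE^P_I$ be the closed forms of $P_\lambda$ and $P^I_\lambda$, so that $\cE^P=\sum_{I\in\Pi}\cE^P_I$ on $H_J$. Since $1-e^{-x}=x-\psi(x)$, Lemma \ref{L:energy} and \eqref{PI} give, for $f\in\cC_J$ and every $\lambda>0$,
\[
\lambda\cE_I(f,f)-\beta_I\le\langle f,(1-P^I_\lambda)f\rangle\le\lambda\cE_I(f,f).
\]
Recall that $\cE^P_I(f,f)=\sup_{\lambda>0}\lambda^{-1}\langle f,(1-P^I_\lambda)f\rangle$. It follows that
\begin{equation}\label{psi-A}
\cE_I(f,f)-\beta_I/\lambda\le\cE^P_I(f,f)\le\cE_I(f,f),\qquad\|\psi(\lambda A_I)^{1/2}f\|_2^2\le\beta_I .
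\end{equation}
Summing over $I$ and letting $|\Pi|\to0$, we get $\cE^P=\cE$ on $\cC$. In particular, $\cE$ is well defined and closable.

\medskip

{\em Step 3: factorization of the closure.} Let $\tilde A_I$ be the operator on $H_I$ associated with the closure of $\cE$ on $\cC_I$. Define $\tilde A_J$ in the same way. We claim that
\begin{equation}\label{factor}
\tilde A_J=\sum_{I\in\Pi}\tilde A_I .
\end{equation}
The forms of both sides are restrictions of $\cE^P$. The algebraic tensor product of the spaces $\cC_I$ is a core for the form of the right side, and it is contained in $\cC_J$. So it suffices to show that each $f=\Phi(\cL(u_1),\dots,\cL(u_k))\in\cC_J$ lies in the form domain of the right side.

By \eqref{compose}, $\cL(u_i)$ is a maximum, over positions at the division times of $\Pi$, of a sum of variables each of which belongs to a single $H_I$. Restrict the positions to finite grids, and replace the maximum by $n^{-1}\log\sum\exp(n\,\cdot)$. With suitable grids, this gives cylinder functions $f_n$ which converge to $f$ a.s.\ and boundedly.

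In each interval $I$, the absolute values of the partial derivatives of $f_n$ sum to at most $\sum_i\|\partial_i\Phi\|_\infty$. Hence $\cE(f_n,f_n)$ is bounded in $n$. Each $f_n$ is a limit, in form norm, of sums of products over the intervals: approximate its defining function by trigonometric polynomials, boundedly and locally in $C^1$. The form domain is a Hilbert space, so it contains $f$ by weak compactness. This proves \eqref{factor}.

\medskip

{\em Step 4: uniqueness.} Let $f\in\cC_J$. The form of $\tilde A_I$ is a restriction of the form of $A_I$, and therefore $(1+\lambda\tilde A_I)^{-1}\le(1+\lambda A_I)^{-1}$. The function $\psi_1(x)=x-1+(1+x)^{-1}$ satisfies $\psi\le\psi_1\le2\psi$. Together with \eqref{psi-A}, this gives
\[
\|\psi(\lambda\tilde A_I)^{1/2}f\|_2^2\le\|\psi_1(\lambda\tilde A_I)^{1/2}f\|_2^2\le\|\psi_1(\lambda A_I)^{1/2}f\|_2^2\le2\beta_I .
\]
Let $K$ be a contraction acting on the factors other than $H_I$. Both $f$ and $Kf$ lie in the form domain of $\tilde A_I$, where the two forms agree. So the linear terms cancel:
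\begin{align*}
\langle f,(e^{-\lambda A_I}-e^{-\lambda\tilde A_I})Kf\rangle
&=\langle\psi(\lambda A_I)^{1/2}f,K\psi(\lambda A_I)^{1/2}f\rangle\\
&\quad-\langle\psi(\lambda\tilde A_I)^{1/2}f,K\psi(\lambda\tilde A_I)^{1/2}f\rangle .
\end{align*}
The right side is at most $3\beta_I$ in absolute value. By \eqref{telescope} and \eqref{factor},
\[
|\langle f,(P_\lambda-e^{-\lambda\tilde A_J})f\rangle|\le3\sum_{I\in\Pi}\beta_I\longrightarrow0\quad\mbox{as }|\Pi|\to0 .
\]
Thus $\cC_J$ is a core for $\cE^P$ on $H_J$. The spaces $H_J$ are invariant under $P_\lambda$, and their union is dense. Hence $\cC$ is a core for $\cE^P$, that is, $P_\lambda=e^{-\lambda A}$.

The limit in \eqref{fdd} is therefore the same for all subsequences, which proves (i) and (ii). Part (iii) follows from (ii), \eqref{holder}, (G1), (G2) and Kolmogorov's tightness criterion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:chaos}]
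The Laplace transform of the measure at $\lambda$ is $\langle F_T,e^{-\eps\cN}F_T\rangle$. By Theorem \ref{T:main} and (G2), it converges to $\langle F,e^{-\lambda A}F\rangle$ for all $\lambda\ge0$. This gives the weak convergence. Smooth truncations of $\cL(u)$ form a Cauchy sequence in form norm. Hence $\cL(u)$ is in the form domain, with energy $2^{2/3}(b-a)/6$, and \eqref{nontrivial} follows.
\end{proof}

\subsection{Local comparison with a stationary profile}\label{S:local}

In this subsection we work in unscaled coordinates. We show that near its maximum, the logarithm of the polymer density does not depend on the data at the two ends of a time slab.

Let $\sigma\ge2$, $M\ge1$ and $\eta\in(0,1)$, and set
\[
r=\sigma^{2/3},\qquad R=Mr,\qquad\theta=8R/\sigma,\qquad d=\eta r .
\]
For positive continuous functions $f,g$, define
\begin{equation}\label{def-U}
U_{f,g}(x)=\log\int\cG(0,x;-\sigma,y)f(y)\,\ud y+\log\int\cG(\sigma,y;0,x)g(y)\,\ud y .
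\end{equation}
We call $f$ {\em admissible} if
\[
\log f(y)\le\inf_{[0,r]}\log f+\frac M{100}\,\sigma^{1/3}\Big(1+\frac{|y|}r\Big)\quad\mbox{for all }y\in\bR .
\]
Let $(V_i^-,V_i^+)$, $i=1,2$, be two copies of \eqref{horizon}, independent of each other and of the noise. Let $U^\pm$ be \eqref{def-U} with $f=e^{V_1^\pm}$ and $g=e^{V_2^\pm}$. By (S1) and time reversal, $(U^-,U^+)$ is, up to additive constants, the sum of two independent copies of $(V^-,V^+)$.

\begin{lemma}\label{L:local}
There are absolute constants $M_0,d_0,C$ with the following property. If $M\ge M_0$ and $d\ge d_0$, there is an event $\Omega_0$, determined by $V^\pm_1,V^\pm_2$ and the noise in $[-\sigma,\sigma]$, such that
\[
\bP(\Omega_0^c)\le C(M^{-1}+M^4\eta^{1/4}),
\]
on which the following holds. Suppose that, for some admissible $f,g$ and some $|x^*|\le R-r$, the maximum of $U_{f,g}$ on $[x^*-r,x^*+r]$ is attained at $x^*$. Then, for all admissible $f',g'$,
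\[
\osc_{[x^*-d,x^*+d]}(U_{f',g'}-U^-)\le10e^{-\sqrt d}.
\]
\end{lemma}

\begin{proof}
We may assume that $M^4\eta^{1/4}\le1$.

{\em Step 1: comparison of increments.} Outside an event of probability $C/M$, we have $\Xi\le M/100$ in \eqref{sheet} for both halves of the slab, and
\[
|V_i^\pm(y)\mp\theta y|\le\frac M{100}\,\sigma^{1/3}(1+|y|/r)\quad\mbox{for all }y\mbox{ and }i=1,2 .
\]
Let $|x|\le R$, and consider the second integral in \eqref{def-U}. Write $y=r\zeta$. We measure the logarithm of the integrand in units of $\sigma^{1/3}$, up to an additive constant.

If $g$ is admissible, this logarithm is at least $-\frac35M^2$ for $\zeta\in[0,1]$, and at most $-\zeta^2/5$ for $|\zeta|\ge3M$. If $g=e^{V_2^+}$, put $\zeta_0=x/r+8M\in[7M,9M]$. Then it is at least $-M^2/2$ for $|\zeta-\zeta_0|\le1$, and at most $-\frac25(\zeta-\zeta_0)^2$ for $\zeta\le3M$. The case $g=e^{V_2^-}$ is symmetric.

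Therefore, all but a fraction $\delta_0=e^{-\sigma^{1/3}}$ of the integral comes from $|y|\le3R$ if $g$ is admissible, and from $\pm y\ge3R$ if $g=e^{V_2^\pm}$. Now let $-R\le x<x'\le R$. By (G1), the ratio $\cG(\sigma,y;0,x')/\cG(\sigma,y;0,x)$ is non-decreasing in $y$, and we compare it with its values at $y=\pm3R$. The first integral in \eqref{def-U} is treated in the same way. For all admissible $f,g$, we obtain
\begin{equation}\label{sandwich}
U^-(x')-U^-(x)-8\delta_0\le U_{f,g}(x')-U_{f,g}(x)\le U^+(x')-U^+(x)+8\delta_0 .
\end{equation}
Note that $\delta_0\le e^{-\sqrt d}$.

{\em Step 2: three independent events.} Put $\omega=\sqrt d\,\eta^{-1/12}$, so that $\theta\omega=8M\eta^{5/12}$. Consider the intervals $Q=[q,q+3d]\subset[-R,R]$ with $q\in d\bZ$. There are at most $2M/\eta$ of them. Realize the two pairs which make up $(U^-,U^+)$ in the form \eqref{horizon}, with the origin moved to $q$. Call their ingredients $Y_i^1,Y_i^2,\Gamma_i$, $i=1,2$.

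Outside an event of probability $CM\eta^{-1}\exp(-c\eta^{-1/6})\le CM\eta^{1/4}$, the processes $U^\pm$ and $Y_i^2-Y_i^1$ oscillate by at most $\omega$ on every $Q$. Define
\begin{align*}
E_1&=\big\{U^+(x)-U^+(q)\le3\omega\mbox{ for }q-\theta^{-2}\le x\le q\big\},\\
E_2&=\big\{\max(\Gamma_1,\Gamma_2)>e^{-3\omega}\big\},\\
E_3&=\big\{U^-(x)-U^-(q+3d)\le3\omega\mbox{ for }q+3d\le x\le q+3d+\theta^{-2}\big\}.
\end{align*}
The event $E_3$ depends only on the increments of the $Y_i^1$ to the right of $Q$, so it is independent of $(E_1,E_2)$. By (S2), $E_1$ and $E_2$ are independent.

Each of the three events has probability at most $C\theta\omega$. For $E_1$ and $E_3$, after scaling, this is the probability that a Brownian motion with bounded drift stays below $3\theta\omega$ for a unit time. For $E_2$, it follows from the bound $C\theta x^{-1}e^{-x/2}$ on the density of $\Gamma_i$. Hence the probability that $E_1\cap E_2\cap E_3$ occurs for some $Q$ is at most
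\[
CM\eta^{-1}(\theta\omega)^3\le CM^4\eta^{1/4}.
\]
Let $\Omega_0$ be the complement of this event and of the two exceptional events above.

{\em Step 3: conclusion.} On $\Omega_0$, choose $Q$ with $x^*$ in its middle third. By \eqref{sandwich}, $\osc_QU_{f,g}\le\omega+1$. The intervals in $E_1$ and $E_3$ lie in $[x^*-r,x^*+r]$. So the maximality of $x^*$ and \eqref{sandwich} force both $E_1$ and $E_3$, and hence $E_2$ fails. By \eqref{horizon},
\[
\osc_Q(U^+-U^-)\le2\cdot e^{-3\omega}\cdot3d\,e^{\omega}\le2e^{-\sqrt d}.
\]
We conclude by applying \eqref{sandwich} to $f',g'$.
\end{proof}

The lemma applies when $f,g$ are random but determined by the noise outside the slab. The same holds for the choice of the spatial origin. We first use it with a slab of macroscopic length.

\begin{lemma}\label{L:top}
Let $u_1,u_2\in\bR^4_\uparrow$, let $s$ be interior to both of their time intervals, and let $\delta>0$. Move the time origin to $Ts$. There are $\sigma_*,M,\eta>0$ such that, with $\sigma=\sigma_*T$ and $T$ large, the following holds with probability at least $1-\delta$. For $i=1,2$, we have $|x^*_{u_i}|\le R-r$, and
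\[
\int_\bR|\cR_{u_i}(s,z)-\nu_Q(z)|\,\ud z\le\delta
\]
for every interval $Q$ which contains $[x^*_{u_i}-\frac d8,x^*_{u_i}+\frac d8]$ and is contained in $[x^*_{u_i}-d,x^*_{u_i}+d]$. Here $\nu_Q$ is the probability density on $Q$ proportional to $e^{U^-}$.
\end{lemma}

\begin{proof}
Choose $\sigma_*$ so that $s\pm\sigma_*$ is still interior to both time intervals. Then $\cR_{u_i}(s,\cdot)$ is proportional to $e^{U_{f,g}}$, where $f$ and $g$ are the Green functions joining the endpoints of $u_i$ to the two ends of the slab. By \eqref{sheet} and \eqref{concentrate}, for large $M$ and with probability close to $1$, these functions are admissible and $|x^*_{u_i}|\le R-r$. Next choose $\eta$ small and apply Lemma \ref{L:local}. Since $d$ is a fixed multiple of $T^{2/3}$, \eqref{concentrate} shows that the mass of $\cR_{u_i}(s,\cdot)$ outside $[x^*_{u_i}-\frac d8,x^*_{u_i}+\frac d8]$ tends to $0$.
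\end{proof}

If two maximizers are within $d/8$ of each other, then one and the same interval $Q=[q,q+\frac{3d}4]$, with $q\in\frac d4\bZ$, satisfies the condition of the lemma for both. Indeed, take the one whose middle third contains the first maximizer. The number of such {\em grid intervals} in $[-R,R]$ does not depend on $T$.

\subsection{Stability of the Malliavin derivative}

We first prove stability for the stationary profile.

\begin{lemma}\label{L:stationary}
Fix $\sigma_*,\theta_*,\lambda>0$ and a compact interval $Q_*$. Let $U$ be given by \eqref{def-U} with $\sigma=\sigma_*T$, where $\log f$ and $\log g$ are Brownian motions with drift $-\theta_*T^{-1/3}$, independent of each other and of the noise. Let $\nu$ be the probability density on $Q=T^{2/3}Q_*$ proportional to $e^U$. With $\eps=\lambda T^{-1/3}$, for all small $\ell$,
\[
\limsup_{T\to\infty}\bE\big\|\nu-\nu^{\eps,[-\ell T,\ell T]}\big\|_{L^1(Q)}\le C\ell^c .
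\]
\end{lemma}

\begin{proof}
Let $\sigma_j=2^{-j}\ell T$, and choose $n$ with $T^{1/4}\le\sigma_n<2T^{1/4}$. We perturb the noise successively on the shells $\{\sigma_j<|\tau|\le2\sigma_j\}$, $j=1,\dots,n$, and finally on $[-\sigma_n,\sigma_n]$. Each intermediate noise is a white noise.

Fix one of these steps. From now on, $\sigma$ denotes the corresponding $\sigma_j$, and $\varrho=\sigma/T$. Let $U,\nu$ be the objects before the step, and $U',\nu'$ those after it. By (S1), each of $U$ and $U'$ is, up to a constant, a Brownian motion with variance $2$ and drift of order $T^{-1/3}$.

{\em Step 1: the size of the perturbation.} Divide $Q$ into $O(\varrho^{-1})$ cells of length $\sigma^{2/3}\varrho^{1/3}$. By \eqref{poinc}, the value of $U-U'$ at a division point has $L^p$ norm at most $C_p\sqrt{\eps\sigma}\le C_p\sigma^{1/3}\varrho^{1/6}$. The oscillations of $U$ and $U'$ on a cell satisfy the same bound. Taking $p=84$, we find that with probability at least $1-C\varrho$,
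\begin{equation}\label{sup-diff}
\sup_Q|U-U'|\le\Delta:=\sigma^{1/3}\varrho^{1/7}.
\end{equation}
In the final step, $\Delta\le CT^{-1/42}$, so that $\bE\|\nu-\nu'\|_{L^1}\to0$. It remains to treat the shells. For these, the two noises agree on $[-\sigma,\sigma]$. We use the notation of Section \ref{S:local} with
\[
M=\varrho^{-1/200},\qquad\eta=\varrho^{1/7}.
\]
Since $\sigma\ge T^{1/4}$, we have $d\ge T^{5/84}$. Also, $\Delta/\sqrt d=\varrho^{1/14}$, and $M^4\eta^{1/4}$ is a positive power of $\varrho$.

{\em Step 2: both measures sit near the same point.} Let $x^*$ be the maximizer of $U$ on $Q$. By Lemma \ref{L:max}, outside an event of probability $C\varrho^c+CT^{-c}$, the point $x^*$ is at distance at least $r$ from the endpoints of $Q$, and
\[
U\le U(x^*)-2\Delta-(\log T)^2\quad\mbox{on }Q\setminus[x^*-d,x^*+d].
\]
By \eqref{sup-diff}, $U'\le U'(x^*)-(\log T)^2$ on the same set. With probability at least $1-C/T$, both $U$ and $U'$ oscillate by at most $\log T$ on each unit interval of $Q$. On these events, $\nu$ and $\nu'$ give mass at most $C/T$ to the complement of $[x^*-d,x^*+d]$.

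{\em Step 3: locating $x^*$ from outside the slab.} By the Chapman--Kolmogorov relation, $U=U_{f,g}$ and $U'=U_{f',g'}$. Here $f,g,f',g'$ now denote the forward and backward solutions at times $\mp\sigma$. They are independent of the noise in $[-\sigma,\sigma]$, and their logarithms are Brownian motions with drift of order $T^{-1/3}$.

Let $K=M^{1/10}$. There are $O(\varrho^{-2/3})$ points $x_0\in r\bZ$ within distance $r$ of $Q$. By a union bound, with probability at least $1-C\varrho$, the following holds for all of them. For both halves of the slab, \eqref{sheet} holds with $\Xi\le K$ when the origin is moved to $x_0$. Moreover,
\[
|\log f(y)-\log f(x_0)|\le K\sigma^{1/3}(1+|y-x_0|/r)\quad\mbox{for all }y,
\]
and likewise for $g,f',g'$.

For small $\ell$, the four functions are then admissible with respect to each origin $x_0$. Put $\hat U=\log f+\log g$. A Gaussian integration in \eqref{def-U} gives
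\[
\sup_Q\Big|U-\hat U+\frac\sigma{12}\Big|\le CK^2\sigma^{1/3}.
\]
Let $\hat x$ be the maximizer of $\hat U$ on $Q$. Then $\hat U(x^*)\ge\hat U(\hat x)-CM^{1/5}\sigma^{1/3}$. Since $\sqrt R=M^{1/2}\sigma^{1/3}$, Lemma \ref{L:max} applied to $\hat U$ shows that $|x^*-\hat x|\le R/2$ outside an event of probability $C\varrho^c$.

{\em Step 4: conclusion.} Apply Lemma \ref{L:local}, with new auxiliary pairs, and with the origin at the point of $r\bZ$ nearest to $\hat x$. This point is independent of the noise in the slab. Outside an event of probability $C\varrho^c$, the oscillation of $U-U'$ on $[x^*-d,x^*+d]$ is at most $20e^{-\sqrt d}$. Together with Step 2, this gives
\[
\bE\|\nu-\nu'\|_{L^1}\le C\varrho^c+CT^{-c}.
\]
We sum this over the $O(\log T)$ shells, for which $\varrho=2^{-j}\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:stable}]
Fix $\delta>0$. Take $\sigma_*,M,\eta$ from Lemma \ref{L:top} with $u_1=u_2=u$, and let $\ell<\sigma_*/2$. Apply that lemma to the original and to the perturbed noise, using the same auxiliary pairs.

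The function $\cR_u(s,\cdot)$ is proportional to a product of two Green functions. By \eqref{poinc}, the perturbation changes the logarithm of this product, at each point, by at most $C\sqrt\ell\,T^{1/3}$ in $L^2$, for $T$ large. After centering and rescaling, both logarithms converge in law, locally uniformly, to a process with a unique maximizer, and their maximizers are tight. So, for small $\ell$ and large $T$, the two maximizers are within $d/8$ of each other with probability at least $1-\delta$.

Consequently, with probability at least $1-3\delta$,
\[
\|\cR_u(s,\cdot)-\cR'_u(s,\cdot)\|_{L^1}\le2\delta+\sum_Q\|\nu_Q-\nu'_Q\|_{L^1},
\]
where the sum is over the grid intervals in $[-R,R]$, and $\nu'_Q$ is the perturbed version of $\nu_Q$. Lemma \ref{L:stationary} applies to each term. Hence the left side tends to $0$ in probability, as $T\to\infty$ and then $\ell\to0$. We conclude by \eqref{Lk} and the inequality
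\begin{equation}\label{interp}
\int\varphi^2\le\Big(\int|\varphi|\Big)^{1/2}\Big(\int|\varphi|^3\Big)^{1/2}.\qedhere
\end{equation}
\end{proof}

\subsection{Convergence of the overlap}\label{S:overlap}

We begin with the overlap of a polymer with itself.

\begin{lemma}\label{L:self}
Let $u=(a,y;b,x)$, and let $J\subset[a,b]$ be an interval. Then $\|\cR_u\|_J^2\to|J|/6$ in $L^1(\Omega)$.
\end{lemma}

\begin{proof}
{\em Step 1: the mean.} By (G1), (G3), \eqref{Lk} and \eqref{interp}, $\bE\int\cR_u(s,z)^2\,\ud z$ converges to a constant $c_*$ which does not depend on $u$ or on $s\in(a,b)$. Hence $\bE\|\cR_u\|_J^2\to c_*|J|$, and $\bE\|Dh(t,0)\|_\cH^2\sim c_*t$.

To find $c_*$, let $Z=\oG(t,0;0,0)$ and $m(t)=\bE\log Z$. By the chaos expansion of $Z$, the variable $e^{-\eps\cN}Z$ is obtained from $Z$ by multiplying the noise by $e^{-\eps}$. By Brownian scaling, it has the law of $\oG(e^{-4\eps}t,0;0,0)$. Differentiating $\bE\log e^{-\eps\cN}Z=m(e^{-4\eps}t)$ in $\eps$ and integrating by parts, we get
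\[
-4t\,m'(t)=-\bE[Z^{-1}\cN Z]=\bE\|D\log Z\|_\cH^2\sim c_*t .
\]
Since $m(t)\sim-t/24$ by (G2), we obtain $c_*=1/6$.

{\em Step 2: an upper bound.} Let $I\subset[a,b]$ be an interval. Perturb the noise on $TI$ with $\eps=T^{-1/2}$, and put $\rho=e^{-\eps}$. Write $h=h^T(u)$ and $\cR=\cR_u$, and let $h'$ and $\cR'$ be their perturbed versions. Then $\bE[e^{h'}|\xi]=e^{h_\rho}$, where $h_\rho$ is computed with the noise multiplied by $\rho$ on $TI$.

Decompose $e^{h_\rho}$ at the two ends of $TI$ by the Chapman--Kolmogorov relation. Apply \eqref{sheet} to each factor, after Brownian scaling for the factor on $TI$. Comparing with (G2) for $h'$, we get
\begin{equation}\label{upper}
h_\rho-\bE[h'|\xi]\le\frac{1-\rho^4}{24}\,T|I|+T^{1/3}\Theta,\qquad\bE|\Theta|\le C .
\end{equation}

Given $\xi$, the variable $h'$ is a convex function of $\tilde\xi$ along Cameron--Martin directions. Indeed, this holds for a mollified noise by the Feynman--Kac formula, and it passes to the limit \cite{BC}. Shift $\tilde\xi$ by $\varphi=\sqrt{1-\rho^2}\,D_{TI}h$, which is determined by $\xi$. By the Cameron--Martin formula, Jensen's inequality and convexity,
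\begin{align*}
h_\rho&\ge\bE[h'(\tilde\xi+\varphi)\,|\,\xi]-\tfrac12\|\varphi\|_\cH^2\\
&\ge\bE[h'|\xi]+(1-\rho^2)\,T\Big(\bE[\langle\cR',\cR\rangle_I|\xi]-\tfrac12\|\cR\|_I^2\Big).
\end{align*}
Combine this with \eqref{upper}, and divide by $\frac12(1-\rho^2)T\sim T^{1/2}$. Since $1+\rho^2\le2$,
\[
\|\cR\|_I^2\le\frac{|I|}6+2\,\bE\big[\|\cR-\cR'\|_I\,\big|\,\xi\big]\,\|\cR\|_I+CT^{-1/6}|\Theta| .
\]

Now sum over the intervals $I$ of a partition of $J$. By \eqref{mono}, $\bE\|\cR-\cR'\|_I^2$ can only increase if $\eps=T^{-1/2}$ is replaced by $T^{-1/3}$. So the Cauchy--Schwarz inequality and \eqref{stable-sum} give
\[
\bE\big(\|\cR\|_J^2-|J|/6\big)_+\to0 .
\]
Together with Step 1, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:overlap}]
We may assume that $I$ is contained in the time intervals of both $u$ and $v$. Let $E=\{s\in I:\pi_u(s)=\pi_v(s)\}$, and fix $s$ in the interior of $I$.

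On the event $\{s\notin E\}$, \eqref{concentrate} shows that $\int\min(\cR_u,\cR_v)(s,z)\,\ud z\to0$ in probability. On the event $\{s\in E\}$, it shows that $x_u^*-x_v^*=o(T^{2/3})$. By Lemma \ref{L:top}, both densities are then close to the same $\nu_Q$, so $\|\cR_u(s,\cdot)-\cR_v(s,\cdot)\|_{L^1}\to0$ in probability. Using \eqref{Lk} with $k=3$ in both cases, we get
\[
\int_\bR\cR_u(s,z)\cR_v(s,z)\,\ud z-1_E(s)\int_\bR\cR_u(s,z)^2\,\ud z\to0\quad\mbox{in }L^1(\Omega).
\]
By \eqref{Lk} with $k=2$, this can be integrated over $s\in I$.

It remains to show that $\int_EX_T(s)\,\ud s\to0$ in $L^1(\Omega)$, where $X_T(s)=\int\cR_u(s,z)^2\,\ud z-\frac16$. By \eqref{Lk}, $X_T$ is bounded in $L^{3/2}(I\times\Omega)$. The function $1_E$ is the limit in $L^3(I\times\Omega)$ of its averages over the intervals of finer and finer deterministic partitions. So it suffices to integrate $X_T$ over a deterministic interval, and this case is Lemma \ref{L:self}.
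\end{proof}

\appendix

\section{Auxiliary results}\label{S:app}

\subsection{Brownian motion near its maximum}

\begin{lemma}\label{L:max}
Let $X$ be a Brownian motion with variance $2$ and drift $\mu$ on an interval $Q$, with $\mu^2|Q|\le K$. Let $x^*$ be its maximizer. For all $m,d>0$,
\begin{align*}
\bP\Big(\sup_{x\in Q,\ |x-x^*|\ge d}X(x)\ge X(x^*)-m\Big)&\le C_K(m/\sqrt d)^{1/4},\\
\bP\big({\rm dist}(x^*,\partial Q)\le d\big)&\le C_K(d/|Q|)^{1/4}.
\end{align*}
\end{lemma}

\begin{proof}
By Girsanov's theorem and the Cauchy--Schwarz inequality, it suffices to prove both bounds for $\mu=0$ with the exponent $1/2$. The second one is then the arcsine law.

For the first one, condition on $x^*$. On each side of $x^*$, the process $X(x^*)-X$ is a constant multiple of a Brownian meander \cite{Den}. A meander of length $L$ has density $\sqrt{\pi L/2}/B(L)$ with respect to the three-dimensional Bessel process $B$ \cite{Imh}. The second moment of this density is $\pi/2$. Finally,
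\[
\bP\Big(\inf_{x\ge d}B(x)\le m\Big)=\bE\min\Big(1,\frac m{B(d)}\Big)\le\frac{Cm}{\sqrt d},
\]
and we apply the Cauchy--Schwarz inequality once more.
\end{proof}

\subsection{A uniform bound for \texorpdfstring{$\oG$}{the normalized Green function}}

\begin{lemma}\label{L:sheet}
The smallest $\Xi$ for which \eqref{sheet} holds satisfies $\|\Xi\|_p\le C_p$, for all $p\ge1$ and $\sigma\ge2$.
\end{lemma}

\begin{proof}
By (G1), the field
\[
X(x,y)=\sigma^{-1/3}\Big(\log\oG(\sigma,\sigma^{2/3}x;0,\sigma^{2/3}y)+\frac\sigma{24}\Big)
\]
is stationary in $(x,y)$, and its law is symmetric in the two variables. By (G2), its moments are bounded, and its increments over a distance $\delta\le1$ have $L^p$ norm at most $C_p\sqrt\delta$. By Kolmogorov's criterion, the supremum of $|X|$ over a unit square has bounded moments. Summing over the squares, we obtain $\bE[\Xi^p]\le C_p\sum_{i,j\in\bZ}(1+|i|+|j|)^{-p}$, which is finite for $p>2$.
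\end{proof}

\end{document}
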